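\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\w}{\omega}
\newcommand{\1}{{\bf 1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
\begin{Large}
$C_2$-cofiniteness of vertex operator algebras with modular invariant trace functions
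\end{Large}
\vskip1cm
{\bf Abstract}
\end{center}
\begin{small}
We prove a converse of the modular invariance theorem of Zhu, Miyamoto and Huang. Let $V$ be a simple self-dual vertex operator algebra of CFT type. Consider a finite set of simple $C_1$-cofinite modules which contains $V$ and is closed under contragredients. If the traces of intertwining operators on these modules converge and are modular invariant, then $V$ is $C_2$-cofinite, and consequently rational. No finite generation, complete reducibility or unitarity is assumed. The modular invariance of the ordinary trace functions alone implies that $V$ is strongly finitely generated.
\end{small}

\section{Introduction}
A vertex operator algebra $V$ is $C_2$-cofinite if the span $C_2(V)$ of the vectors $a_{(-2)}b$ has finite codimension. Zhu \cite{Zh} introduced this condition to prove that the trace functions of a rational vertex operator algebra span a representation of $SL_2(\Z)$. Miyamoto \cite{Mi1} and Huang \cite{H2} extended his theorem to traces of intertwining operators, which is the form of modular invariance postulated by Moore and Seiberg \cite{MS}. In this article we show that, for $C_1$-cofinite modules, this conclusion forces $V$ to be $C_2$-cofinite.

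Our starting point is Abe's work \cite{Ab1} on the $2$-cycle permutation orbifold $(V\otimes V)^\sigma$. He names modular invariance and the existence of fusion products as the main benefits of $C_2$-cofiniteness, and stresses how hard the condition is to verify. The orbifold problem studied there has since been solved, by Abe \cite{Ab2} for $2$-cycles, by Miyamoto \cite{Mi2} for solvable groups, and by Riesen \cite{Ri} for all finite groups (see also \cite{Mi3}). These results pass $C_2$-cofiniteness from one algebra to another. We ask instead whether the condition is dispensable: can a vertex operator algebra have fusion products and modular invariance without it?

Earlier converses of Zhu's theorem keep $C_2$-cofiniteness as a hypothesis. Under it, McRae \cite{Mc} deduced rigidity of the module category from modular invariance, and Wang and Yang \cite{WY} deduced rationality, answering a question of Dong and Ren. For vertex operator algebras of moonshine type, Miyamoto \cite{Mi4} obtained $C_2$-cofiniteness by means of Borcherds's Lie algebra, a method special to central charge $24$.

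Let $V$ be simple, self-dual and of CFT type. Let $\M$ be a finite set of simple $C_1$-cofinite modules which contains $V$ and is closed under contragredients. Here $C_1$-cofiniteness is the usual condition for the existence of fusion products. We call $\M$ \emph{modular for} a module $W$ if the traces of intertwining operators of the types $\binom{M}{W\,M}$, $M\in\M$, converge and span a space stable under $SL_2(\Z)$. Our main result, Theorem \ref{main}, is the following.
\begin{quote}
\emph{$V$ is $C_2$-cofinite and rational if and only if there is such a set $\M$ which is modular for every module $W$.}
\end{quote}
The set $\M$ need not contain all simple modules or be closed under fusion. What we prove is $C_2$-cofiniteness; rationality then follows from \cite{WY}. Modularity for $W=V$ alone, which involves only Zhu's trace functions, implies that $V$ is strongly finitely generated (Theorem \ref{fg}). It implies $C_2$-cofiniteness when $V$ is quasi-lisse (Theorem \ref{ql}). We do not know whether it does so in general, or whether $C_1$-cofiniteness can be dropped. In particular, we do not settle the conjecture that rationality alone implies $C_2$-cofiniteness.

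The proof uses two-point functions on a torus whose insertion points differ by a half period. The torus is a double cover of the sphere branched at four points, so in view of \cite{BDM} these can be regarded as four-point functions in the twisted sector of the $2$-cycle permutation orbifold. As in Miyamoto's arguments \cite{Mi2,Mi3}, we insert vectors orthogonal to $C_2(V)$. If $V/C_2(V)$ needs infinitely many generators, this produces modular forms which vanish to too high an order at the cusp.

The main difficulty is the case in which $V/C_2(V)$ is finitely generated but infinite dimensional. A nonzero point of its spectrum gives a series $\theta(t)=\sum_D\theta_Dt^D$ of vectors orthogonal to $C_2(V)$. On modules other than $V$ its matrix coefficients may grow exponentially in $t$, and then nothing vanishes at the cusp. These matrix coefficients solve a linear differential system. We realize \emph{all} solutions of that system in a module, and take the determinant of the corresponding two-point functions. By Liouville's formula only one exponential factor survives, and it can be removed. We obtain polynomials $P(v_1,\dots,v_n)\in\C[t]$, multilinear in $v_k\in V$, with
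\begin{align}\label{key}
\deg P(v_1,\dots,v_n)\leq \tfrac13\left(|v_1|+\dots+|v_n|\right)+\text{constant},
\end{align}
where $|v|$ is the weight of $v$. A computation on the sphere shows that no such inequality holds with a coefficient smaller than $1$.

In Section \ref{s2} we fix notation and recall the known results we use. Section \ref{s3} bounds the order of vanishing of two-point functions at half periods. Section \ref{s4} proves finite generation. In Section \ref{s5} we construct the differential system and the polynomials $P$, and bound their degrees from below. In Section \ref{s6} we prove \eqref{key} and the main theorem.

\section{Preliminaries}\label{s2}
Throughout, $V=\bigoplus_{d\geq0}V_d$ is a simple vertex operator algebra of central charge $c$ with $V_0=\C\1$. We assume that it has a nondegenerate invariant bilinear form, normalized by $(\1,\1)=1$. We write $V_+=\bigoplus_{d>0}V_d$ and $V_{\leq d}=\bigoplus_{k\leq d}V_k$. The quotient $R=V/C_2(V)$ is a graded commutative Poisson algebra, with product induced by $a_{(-1)}b$ and bracket induced by $a_{(0)}b$. It is finitely generated if and only if $V$ is strongly finitely generated \cite{Li}.

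By a \emph{module} we mean a weak module which is a direct sum of finite dimensional generalized $L_0$-eigenspaces, with eigenvalues in a finite union of sets $\rho+\Z_{\geq0}$. Intertwining operators may be logarithmic. A simple module has a grading $M=\bigoplus_{k\geq0}M(k)$ by \emph{level}, with $M(0)\neq0$. A module $M$ is $C_1$-cofinite if the span $C_1(M)$ of the vectors $a_{(-1)}m$ with $a\in V_+$, $m\in M$ has finite codimension.

We write $X^T$ for the transpose of an operator $X$. For $a\in V_h$, the mode $a_{(k)}$ acts on a contragredient module $M'$ as the transpose of
\begin{align}\label{adj}
a_{(k)}^\dagger=(-1)^h\sum_{l\geq0}\frac1{l!}(L_1^la)_{(2h-2-k-l)}.
\end{align}
On $V$, the operator $a_{(k)}^\dagger$ is the adjoint of $a_{(k)}$. In particular $L_1V_1=0$.

A \emph{$C_1$-family} is a finite set $\M=\{M^0=V,M^1,\dots,M^r\}$ of inequivalent simple $C_1$-cofinite modules which is closed under contragredients. We fix one, and denote by $\varepsilon_i$ the lowest weight of $M^i$ minus $c/24$. Put
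\[
E^i=(M^i)'\otimes M^i,\qquad E=\bigoplus_iE^i.
\]
The $E^i$ are inequivalent simple $V\otimes V$-modules \cite[Section 4.7]{FHL}. We grade $E$ by the sum of the two levels, and write $E_{\leq\ell}$ for the part of level at most $\ell$.

Let $f(y)$ be a rational function with expansions $\sum f^0_ky^k$ at $0$ and $\sum f^\infty_ky^k$ at $\infty$. For $a\in V$ we define an operator on $E$ by the finite sums
\begin{align*}
a\langle f\rangle(m'\otimes m)=\sum_kf_k^\infty\,a_{(k)}^Tm'\otimes m-\sum_kf_k^0\,m'\otimes a_{(k)}m.
\end{align*}
For $a\in V_h$,
\begin{align}\label{shift}
a_{(k)}^T\otimes1\text{ raises the level by }k+1-h,\quad 1\otimes a_{(k)}\text{ by }h-1-k.
\end{align}

Let $\D^i$ be the space of $\lambda\in(E^i)^*$ such that for each $a\in V$ there is $N\geq0$ with $\lambda\circ a\langle(y-1)^Ng\rangle=0$ for all $g\in\C[y^{\pm1}]$. For such $\lambda$, the series $\lambda(m'\otimes Y(a,y)m)$ and $\lambda(Y(a,y)^Tm'\otimes m)$ are the expansions at $0$ and $\infty$ of one rational function. Define $(Y(a,x)\lambda)(m'\otimes m)$ to be its expansion in $x=y-1$. This is the $Q(1)$-compatibility condition of Huang and Lepowsky, and the following holds for any vertex operator algebra.

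\begin{theorem}[\cite{HL}, \cite{HLZ}]\label{HL}
The space $\D^i$ is a weak $V$-module. For a module $W$, the homomorphisms $\varphi:W\to\D^i$ correspond bijectively to the intertwining operators $\mathcal Y$ of type $\binom{M^i}{W\,M^i}$, by $\varphi(w)(m'\otimes m)=\langle m',\mathcal Y(w,1)m\rangle$.
\end{theorem}

Put $\D=\bigoplus_i\D^i\subset E^*$. If $f\in\C[y^{\pm1}]$ has the expansion $\sum_{k\geq0}f_k(y-1)^k$, the residue theorem gives
\begin{align}\label{res}
\lambda\circ a\langle f\rangle=\sum_{k\geq0}f_k\,a_{(k)}\lambda\qquad(\lambda\in\D).
\end{align}
In particular $L_0\lambda=\lambda\circ\Lambda$, where $\Lambda=\w\langle y-1\rangle$ raises the level by at most $1$. The space $\Hom_V(V,\D^i)$ is spanned by the map $\iota_i$ corresponding to the action of $V$ on $M^i$. We put $\iota=\sum_i\iota_i$.

Next we recall trace functions. Define $c_k$ by $\exp(\sum_{k\geq1}c_kz^{k+1}\partial_z)z=e^z-1$, and put $U=\exp(\sum_{k\geq1}c_kL_k)$. Then $UY(u,z)U^{-1}=Y(e^{zL_0}Uu,e^z-1)$. If $\varphi\in\Hom_V(W,\D)$ corresponds to intertwining operators $\mathcal Y_0,\dots,\mathcal Y_r$, we set
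\[
Z_\varphi(w,\tau)=\sum_i\tr_{M^i}\mathcal Y_i(Uw,1)q^{L_0-c/24},\qquad q=e^{2\pi i\tau}.
\]
Let $\cZ(W)$ be the space of all $Z_\varphi$. Thus $\cZ(V)$ is spanned by Zhu's trace functions of the $M^i$.

For $\gamma\in SL_2(\Z)$ we write $j=\gamma_{21}\tau+\gamma_{22}$. We say that $\M$ is \emph{modular for $W$} if all $Z_\varphi(w,\tau)$ converge on the upper half plane $\HH$ and $\cZ(W)$ is stable under
\[
(Z|\gamma)(w,\tau)=Z(j^{-L_0}w,\gamma\tau).
\]
The branch of $\log j$ does not matter, since $e^{2\pi iL_0}$ is an automorphism of $W$.

\begin{theorem}\label{known}
\begin{enumerate}
\item[{\rm(1)}] {\rm(\cite{Zh}, \cite{Mi1}, \cite{H2}, \cite{ABD})} If $V$ is $C_2$-cofinite and rational, its simple modules form a $C_1$-family which is modular for every module.
\item[{\rm(2)}] {\rm(\cite{WY})} Suppose that $V$ is $C_2$-cofinite and that the transform of its trace function under $\tau\mapsto-1/\tau$ is a linear combination of trace functions of simple modules. Then $V$ is rational.
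\end{enumerate}
\end{theorem}

For $k\geq2$, let $\wp_k(z,\tau)$ be the elliptic function for the lattice $2\pi i(\Z+\Z\tau)$ which is holomorphic off the lattice and equals $z^{-k}+O(z)$ at $0$. It satisfies $\wp_k(z/j,\gamma\tau)=j^k\wp_k(z,\tau)$. With $y=e^z$, it is a power series in $y$ and $q/y$ which converges for $|q|<|y|<1$. As a series in $q$ it has coefficients rational in $y$, and this series converges at $y=-1$ for $|q|<1$.

Suppose that $\M$ is modular for $W$. For $u\in V$ and $w\in W$ we define the two-point function by the finite sum
\[
F_\varphi(u,w;z,\tau)=Z_\varphi(u_{(-1)}w,\tau)+\sum_{k\geq1}\wp_{k+1}(z,\tau)Z_\varphi(u_{(k)}w,\tau).
\]
It is elliptic in $z$. If $u$ is homogeneous and $Z_\varphi|\gamma=Z_{\varphi'}$, the definition gives
\begin{align}\label{cov}
j^{-|u|}F_\varphi(u,j^{-L_0}w;z/j,\gamma\tau)=F_{\varphi'}(u,w;z,\tau).
\end{align}
To expand it, put
\[
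\xi^i_{k,l}(u)=\sum_ee^*\otimes{\rm pr}_l\,Y(Uu,1)e\ \in E_{\leq k+l},
\]
where $e$ runs over a basis of $M^i(k)$, $e^*$ is the dual basis, and ${\rm pr}_l$ is the projection to $M^i(l)$. The following is Zhu's recursion formula.

\begin{proposition}\label{zhu}
Let $\varphi$ take values in $\D^i$. Then
\begin{align}\label{exp}
F_\varphi(u,w;z,\tau)=q^{\varepsilon_i}\sum_{k,l\geq0}\varphi(Uw)\bigl(\xi^i_{k,l}(u)\bigr)\,(q/y)^ky^l
\end{align}
for $|q|<|y|<1$. The function $q^{-\varepsilon_i}F_\varphi(u,w;\pi i,\tau)$ is holomorphic in $|q|<1$. Its constant term is the value at $y=-1$ of the rational function
\begin{align}\label{top}
\sum_e\varphi(Uw)\bigl(e^*\otimes Y(y^{L_0}Uu,y)e\bigr),
\end{align}
where $e$ runs over a basis of $M^i(0)$.
\end{proposition}
\begin{proof}
The right hand side of \eqref{exp} is the formal series
\[
\tr_{M^i}\mathcal Y(Uw,1)Y(y^{L_0}Uu,y)q^{L_0-c/24}.
\]
Its $q$-coefficients are expansions at $0$ of rational functions of $y$ with poles only at $0,1,\infty$. By associativity its expansion at $z=0$ is $Z_\varphi(Y(u,z)w,\tau)$. By cyclicity of the trace, the substitution $y\mapsto qy$ turns its expansion at $0$ into its expansion at $\infty$. Each $\wp_k$ has the same property. The $2\pi i$-periodic version of the Weierstrass zeta function has it up to a nonzero additive constant.

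Subtract the polar part at $z=0$ using these functions. What remains is a $q$-series $f(y)$ of Laurent polynomials such that $f(qy)-f(y)$ is a nonzero constant times $Z_\varphi(u_{(0)}w,\tau)$. Comparing powers of $y$ shows that $Z_\varphi(u_{(0)}w,\tau)=0$ and that $f$ is independent of $y$. Hence $f=Z_\varphi(u_{(-1)}w,\tau)$. This proves \eqref{exp} formally. The remaining assertions follow from the properties of $\wp_k$.
\end{proof}

\section{Two-point functions at half periods}\label{s3}
All estimates $O(\cdot)$ in this section are for $\im\tau\to\infty$, uniformly on vertical strips. We begin with a standard Wronskian argument (cf.\ \cite{Ma}).

\begin{lemma}\label{val}
Let $k\in\C$. Let $\mathcal F\neq0$ be a space of holomorphic functions on $\HH$, of finite dimension $d$, stable under $f\mapsto j^{-k}f(\gamma\tau)$ for all $\gamma\in SL_2(\Z)$. If every $f\in\mathcal F$ is $O(|q|^\nu)$, then $\nu\leq(\re k+d-1)/12$.
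\end{lemma}
\begin{proof}
Dividing by $\eta(\tau)^{2k}$, where $\eta$ is the Dedekind eta function, we may assume that $k=0$. The Wronskian of a basis is nonzero, has weight $d(d-1)$, and is $O(|q|^{d\nu})$ by Cauchy's estimates. Its quotient by $\eta^{2d(d-1)}$ transforms by a character of $SL_2(\Z)$. The twelfth power of this quotient is therefore a nonzero invariant holomorphic function, and it cannot tend to zero at the cusp. Thus $d\nu\leq d(d-1)/12$.
\end{proof}

\begin{lemma}\label{half}
Let $\mathcal G$ be a space of dimension at most $d$ of functions $G(z,\tau)$ which are elliptic in $z$ and holomorphic off the lattice. Suppose that $\mathcal G$ is stable under $G\mapsto j^{-k}G(z/j,\gamma\tau)$, and that every $G\in\mathcal G$ satisfies
\[
G(\pi i,\tau)=O(|q|^\mu),\qquad G(\pi i\tau,\tau),\ G(\pi i\tau+\pi i,\tau)=O(|q|^{\mu+\nu/2}).
\]
If $G(\pi i,\tau)\not\equiv0$ for some $G\in\mathcal G$, then
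\[
\nu+3\mu\leq\frac{\re k}4+\frac{d^3-1}{12}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the span of the products $G_1(\pi i,\tau)G_2(\pi i\tau,\tau)G_3(\pi i\tau+\pi i,\tau)$ with $G_1,G_2,G_3\in\mathcal G$. The group $SL_2(\Z)$ permutes the three half periods, so $\mathcal F$ is stable in weight $3k$. It permutes them transitively, so $\mathcal F\neq0$. The elements of $\mathcal F$ are $O(|q|^{\nu+3\mu})$, and Lemma \ref{val} applies.
\end{proof}

At $z=\pi i\tau$ and $z=\pi i\tau+\pi i$ we have $y=q/y=\pm q^{1/2}$. So the gain $|q|^{\nu/2}$ in Lemma \ref{half} occurs whenever the expansion in $y$ and $q/y$ starts in total degree at least $\nu$.

\begin{proposition}\label{prim}
Suppose that $\M$ is modular for $V$, and let $C\geq0$ be an integer. If $D$ is sufficiently large, there is no nonzero primary vector $\theta\in V_D$ such that $\iota(\theta)$ vanishes on $E_{\leq D-C}$.
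\end{proposition}
\begin{proof}
Let $\theta$ be such a vector, so that $U\theta=\theta$. Choose $u\in V_D$ with $(\theta,u)\neq0$, and let $\mathcal G$ be the span of the functions $F_{\iota_i}(u,\theta;z,\tau)$. By \eqref{cov} it is stable in weight $2D$. By Proposition \ref{zhu} it satisfies the estimates of Lemma \ref{half} with $\mu=\min_i\re\varepsilon_i$ and $\nu=D-C$.

Since $L_1\theta=0$, for homogeneous $b\in V$ we have
\[
(\1,Y(\theta,1)Y(b,y)\1)=(-1)^D(1-y)^{-D-|b|}(e^{L_{-1}}\theta,b),
\]
which is zero if $|b|<D$. As $Uu-u\in V_{\leq D-1}$, the function \eqref{top} for $i=0$ is $(\theta,u)(-y)^D(1-y)^{-2D}$. It is nonzero at $y=-1$. Lemma \ref{half} now gives
\[
D-C+3\mu\leq\frac D2+\frac{(r+1)^3-1}{12},
\]
so $D$ is bounded.
\end{proof}

\section{On the finite generation of $V/C_2(V)$}\label{s4}
In this section we prove the following theorem.

\begin{theorem}\label{fg}
If $V$ has a $C_1$-family which is modular for $V$, then $V$ is strongly finitely generated.
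\end{theorem}

The $C_1$-cofiniteness enters only through the next lemma, a form of the reduction used by Nahm \cite{Na} and Huang \cite{H1}.

\begin{lemma}\label{red}
There is $\ell_0\geq0$ such that, for $\ell>\ell_0$, the space $E_{\leq\ell}$ is spanned by $E_{\leq\ell-1}$ and the vectors
\[
a\langle(y-1)^{2h-1}g\rangle\xi\qquad(a\in V_h,\ 1\leq h\leq\ell,\ g\in\{1,y^{-1}\},\ \xi\in E_{\leq\ell-h}).
\]
\end{lemma}
\begin{proof}
Let $\xi=m'\otimes m$ have level $\ell-h$. By \eqref{shift}, modulo $E_{\leq\ell-1}$ the displayed vector is $m'\otimes a_{(-1)}m$ for $g=y^{-1}$, and $a_{(2h-1)}^Tm'\otimes m$ for $g=1$.

For $b\in V_{h-l}$, the mode $b_{(2h-1-l)}$ is a multiple of $(L_{-1}^lb)_{(2h-1)}$. Hence by \eqref{adj}, the operator $a_{(-1)}$ on $(M^i)'$ equals $\tilde a_{(2h-1)}^T$ for some $\tilde a\in V_h$. The span in the lemma therefore contains the level $\ell$ parts of $(M^i)'\otimes C_1(M^i)$ and $C_1((M^i)')\otimes M^i$. For large $\ell$ these span the whole level $\ell$ part of $E^i$.
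\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
Let $\theta\in V_D$ be orthogonal to $C_2(V)$ and to all $a_{(-1)}b$ with $a,b\in V_+$. It suffices to show that $\theta=0$ when $D$ is large. By \eqref{adj},
\[
a_{(k)}\theta=0\qquad(a\in V_h,\ 1\leq h<D,\ k\geq2h-1).
\]
Also $L_1\theta=0$, because $L_{-1}V\subset C_2(V)$. Thus $\theta$ is primary if $D>2$. By \eqref{res}, the functional $\lambda=\iota(\theta)$ kills the vectors displayed in Lemma \ref{red} whenever $h<D$.

Fix a linear map $\pi:E_{\leq\ell_0+1}\to E_{\leq\ell_0}$ such that $\xi-\pi\xi$ is always a linear combination of those vectors with $h\leq\ell_0+1$. If $D>\ell_0+1$, then
\[
D\lambda(\xi)=\lambda(\Lambda\xi)=\lambda(\pi\Lambda\xi)\qquad(\xi\in E_{\leq\ell_0}).
\]
For large $D$, the number $D$ is not an eigenvalue of the fixed operator $\pi\Lambda$ on $E_{\leq\ell_0}$. Then $\lambda$ vanishes on $E_{\leq\ell_0}$. By Lemma \ref{red} and induction it vanishes on $E_{\leq D-1}$. Proposition \ref{prim} gives $\theta=0$.
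\end{proof}

\section{Irregular vectors}\label{s5}
This section does not use modular invariance. We assume that there is an algebra homomorphism $p:R\to\C$ which is nonzero in some positive degree, and we regard $p$ as a function on $V$.

Let $\K$ be the ring of formal series $\sum k_{\rho,l}t^\rho(\log t)^l$ with complex coefficients, in which $l$ is bounded and $\rho$ lies in a finite union of sets $\rho_0+\Z_{\geq0}$. It is torsion free over $\C[t]$. An \emph{irregular vector} is a series $\psi=\sum\psi_{\rho,l}t^\rho(\log t)^l$ of the same shape, with coefficients in $\D$, such that
\begin{align}\label{irr}
\begin{split}
&a_{(2h-1)}\psi=p(a)t^h\psi,\qquad a_{(k)}\psi=0\qquad(a\in V_h,\ k\geq2h),\\
&L_1\psi=0,\qquad L_0\psi=t\,\partial_t\psi.
\end{split}
\end{align}
For the Virasoro algebra, vectors of this kind were introduced by Gaiotto \cite{Ga}.

There is one evident example. Define $\theta_D\in V_D$ by $(\theta_D,v)=(-1)^Dp(v)$ for $v\in V_D$, and put $\theta(t)=\sum_{D\geq0}\theta_Dt^D$. By \eqref{adj}, $\theta(t)$ satisfies \eqref{irr}. So $\iota(\theta(t))$ is an irregular vector, and it is nonzero because $\theta_0=\1$.

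Let $J$ be the $\C[t]$-submodule of $E[t]$ generated by the elements
\begin{align}\label{rel}
a\langle(y-1)^{2h-1}g\rangle\xi-g(1)p(a)t^h\xi,\qquad\w\langle(y-1)^2\rangle\xi,
\end{align}
where $a\in V_h$, $h\geq1$, $g\in\C[y^{\pm1}]$ and $\xi\in E$. Let $H$ be the quotient of $E[t]/J$ by its torsion. It decomposes as $H=\bigoplus_iH^i$ in accordance with $E=\bigoplus_iE^i$.

\begin{lemma}\label{H}
\begin{enumerate}
\item[{\rm(1)}] $H$ has a finite $\C[t]$-basis $b_1,\dots,b_n$ which is a union of bases of the $H^i$. There is a constant $C_0$ such that the coordinates of every element of $E_{\leq\ell}$ have degree at most $\ell+C_0$.
\item[{\rm(2)}] The irregular vectors form a space of dimension $n$, and $n\geq1$. It has a basis $\psi^1,\dots,\psi^n$, each member having coefficients in a single $\D^i$, such that
\[
\det\bigl(\psi^\beta(b_\alpha)\bigr)=t^\sigma e^{g_0(t)}
\]
for some $\sigma\in\C$ and $g_0\in t\,\C[t]$.
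\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lemma \ref{red} and induction give $E_{\leq\ell}\subset J+\sum_{s=0}^\ell t^sE_{\leq\ell_0}$. Thus each $H^i$ is finitely generated and torsion free, hence free. The bound on degrees follows from the same inclusion.

(2) The commutator formula gives
\[
[\Lambda,a\langle f\rangle]=a\langle(y-1)f'-(h-1)f\rangle\qquad(a\in V_h,\ f\in\C[y^{\pm1}]).
\]
For $f=(y-1)^{2h-1}g$, the function on the right is $(y-1)^{2h-1}\tilde g$ with $\tilde g(1)=hg(1)$. For $a=\w$ and $f=(y-1)^2$, it is $f$. Hence $\nabla=t\partial_t+\Lambda$ preserves $J$. By the Leibniz rule it preserves torsion, so it acts on $H$.

By \eqref{res} and the definition of $\D$, the irregular vectors are exactly the restrictions to $E$ of the $\C[t]$-linear maps $\psi:H\to\K$ with $\psi\circ\nabla=t\partial_t\circ\psi$. Write $\nabla b_\alpha=\sum_{\alpha'}A_{\alpha\alpha'}(t)b_{\alpha'}$. The matrix $A$ is polynomial and block diagonal. The irregular vectors thus correspond to the solutions $v=(\psi(b_\alpha))_\alpha\in\K^n$ of
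\begin{align}\label{ode}
t\,\partial_tv=A(t)v.
\end{align}
This system is regular singular at $0$, so it has a block diagonal fundamental matrix over $\K$. Its determinant $\delta$ satisfies $t\partial_t\delta=(\tr A)\delta$, which gives the asserted formula after scaling. In particular $\delta$ is a unit of $\K$, so every solution is a constant linear combination of the columns. Finally $n\geq1$ because $\iota(\theta(t))\neq0$.
\end{proof}

\begin{lemma}\label{W}
There is a module $\W\subset\D$ which contains the coefficients of all irregular vectors.
\end{lemma}
\begin{proof}
Call $2|a|-1-k$ the \emph{defect} of a mode $a_{(k)}$ with $a$ homogeneous. Let $\n$ be the span of the modes of defect at most $0$ with $|a|\geq1$. Such a mode lowers weights by at least $|a|$. Every mode of negative defect lies in $\n$, since $\1_{(k)}=0$ for $k\geq0$. Write $\n^k$ for the span of the products of $k$ elements of $\n$.

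Let $\W$ be the span of the generalized $L_0$-eigenvectors in $\D$ which are killed by $\n^k$ for some $k$. By \eqref{irr} it contains all the coefficients $\psi_{\rho,l}$, because $\re\rho$ is bounded below.

The commutator of modes of defects $s$ and $s'$ is a linear combination of modes of defect at most $s+s'-1$. Let $X$ be a mode of defect $s\geq0$. Its iterated commutator with $s+1$ elements of $\n$ lies in $\n$. Its iterated commutator with $m>s$ elements therefore lies in $\n^{m-s}$. Moving $X$ to the left, we see that $\n^k\lambda=0$ implies $\n^{k+s}X\lambda=0$. Hence $\W$ is a weak submodule.

The space $\D_0=\{\lambda\in\D\mid\n\lambda=0\}$ is $L_0$-stable. By \eqref{res} and Lemma \ref{red} it embeds in $(E_{\leq\ell_0})^*$, so it is finite dimensional. Let $\Sigma$ be the spectrum of $L_0$ on it. A nonzero generalized eigenvector in $\W$ is carried to a nonzero vector of $\D_0$ by a suitable product of modes in $\n$. Thus the weights of $\W$ lie in $\Sigma+\Z_{\geq0}$.

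Choose a homogeneous basis of $V_+$. On a given generalized eigenspace of $\W$, only finitely many of its modes in $\n$ act nontrivially. They map it to eigenspaces of lower weight, and their common kernel lies in $\D_0$. By induction on the real part of the weight, all generalized eigenspaces are finite dimensional.
\end{proof}

We now insert a vector of $V$ at the point $y=-1$. Let $\xi=m'\otimes m\in E_{\leq\ell}$ and $v\in V_d$. By \eqref{rel},
\[
(y-1)^{2d}\,m'\otimes Y(v,y)m=(y-1)^{2d}\,Y(v,y)^Tm'\otimes m
\]
as series with coefficients in $H$, so both sides are Laurent polynomials. Hence $m'\otimes Y(v,y)m$ is the expansion of an $H$-valued rational function. We denote its value at $y=-1$ by $[\xi;v]\in H$, and extend this bilinearly.

Compute the coefficient of $y^k$ from the left hand side if $k\leq0$, and from the right hand side if $k>0$. Then \eqref{shift} shows that
\begin{align}\label{lev}
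[\xi;v]\text{ lies in the image of }E_{\leq\ell+d}\qquad(\xi\in E_{\leq\ell},\ v\in V_{\leq d}).
\end{align}

\begin{lemma}\label{ward}
Let $a\in V_h$ with $h\geq1$, let $g\in\C[y^{\pm1},(y+1)^{-1}]$, and put $f=(y-1)^{2h-1}g$. Let $\sum f_k(y+1)^k$ be the expansion of $f$ at $-1$, and put $a\{f\}=\sum f_ka_{(k)}$. Then
\[
[\xi;a\{f\}v]=[a\langle f\rangle\xi;v]-g(1)p(a)t^h[\xi;v].
\]
\end{lemma}
\begin{proof}
By Lemma \ref{H}\,(2), it suffices to check the identity after applying an irregular vector $\psi$. By Lemma \ref{W} and Theorem \ref{HL}, the coefficients of $\psi$ are matrix coefficients of intertwining operators. Hence the coefficients of $\psi(m'\otimes Y(a,y)Y(v,y_1)m)$ are rational functions of $y$ and $y_1$, with the usual commutativity and associativity properties \cite{FHL}. Put $y_1=-1$, multiply by $f(y)$, and sum the residues at $y=0,\infty,-1,1$. By \eqref{irr}, the residue at $1$ is $g(1)p(a)t^h\psi([\xi;v])$. The other three residues give the other two terms.
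\end{proof}

Let $\xi_0=\sum_i\sum_ee^*\otimes e\in E$, where $e$ runs over a basis of $M^i(0)$. Put $T(v)=[\xi_0;v]$, and define
\[
P(v_1,\dots,v_n)=\det\bigl(T(v_1),\dots,T(v_n)\bigr)\in\C[t],
\]
the determinant being taken in the basis $b_1,\dots,b_n$.

\begin{lemma}\label{nonzero}
There are $v_1,\dots,v_n\in V$ with $P(v_1,\dots,v_n)\neq0$.
\end{lemma}
\begin{proof}
Otherwise there is a nonzero $\C[t]$-linear map $\phi:H\to\C[t]$ which kills every $T(v)$. The space
\[
\mathcal X=\{\xi\in E\mid\phi([\xi;v])=0\text{ for all }v\in V\}
\]
contains $\xi_0$, and it is stable under the operators $a\langle f\rangle$ of Lemma \ref{ward}.

Since $f$ may have a pole of any order at $-1$, its expansions at $0$ and $\infty$ can be prescribed independently to any finite order. Hence $\mathcal X$ is stable under $1\otimes a_{(k)}$ and $a_{(k)}^T\otimes1$ separately, so it is a $V\otimes V$-submodule. The $E^i$ are simple and inequivalent, and $\xi_0$ has a nonzero component in each. Therefore $\mathcal X=E$. Taking $v=\1$ gives $\phi=0$, a contradiction.
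\end{proof}

\begin{proposition}\label{lower}
There are $v_2,\dots,v_n\in V$ and integers $h\geq1$, $d\geq0$ with the following property. For every sufficiently large $k$, some $v\in V_{\leq kh+d}$ satisfies
\[
\deg P(v,v_2,\dots,v_n)\geq kh.
\]
\end{proposition}
\begin{proof}
Take $v_1,\dots,v_n$ as in Lemma \ref{nonzero}, with $v_1\in V_{\leq d}$. Define $\phi:H\to\C[t]$ by $\phi=\det(\,\cdot\,,T(v_2),\dots,T(v_n))$. Choose $x\in V_h$, $h\geq1$, with $p(x)=-1$, and put
\[
f=\frac{2(y-1)^{2h-1}}{y+1},\qquad X=x\{f\},\qquad B=x\langle f\rangle.
\]
The pole of $f$ at $-1$ is simple, so $X$ raises weights by at most $h$. The function $f$ is regular at $0$ and is $O(y^{2h-2})$ at $\infty$. So by \eqref{shift}, $B$ raises levels by at most $h-1$.

Lemma \ref{ward} reads $[\xi;Xv]=[B\xi;v]+t^h[\xi;v]$. Therefore
\[
P(X^kv_1,v_2,\dots,v_n)=t^{kh}\sum_{s=0}^k\binom ks\phi_s(t),\qquad\phi_s(t)=t^{-sh}\phi([B^s\xi_0;v_1]).
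\]
By \eqref{lev} and Lemma \ref{H}\,(1), the Laurent polynomial $\phi_s$ has degree at most $C-s$, with $C$ independent of $s$. Moreover $\phi_0=P(v_1,\dots,v_n)$ is a nonzero polynomial, say of degree $d_0\geq0$.

The coefficient of $t^{d_0}$ in $\sum_s\binom ks\phi_s$ is thus a polynomial in $k$, and it is nonzero at $k=0$. It is then nonzero for all large $k$. For these $k$ we take $v=X^kv_1$.
\end{proof}

\section{$C_2$-cofiniteness of $V$}\label{s6}
We can now state and prove the main theorem.

\begin{theorem}\label{main}
Let $V$ be a simple self-dual vertex operator algebra of CFT type. Then $V$ is $C_2$-cofinite and rational if and only if it has a $C_1$-family which is modular for every module.
\end{theorem}

The ``only if'' part is Theorem \ref{known}\,(1). For the converse we need the inequality \eqref{key}.

\begin{lemma}\label{upper}
Let $p$ be as in Section \ref{s5}, and suppose that $\M$ is modular for the module $\W$ of Lemma \ref{W}. There is a constant $C$ such that
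\[
\deg P(v_1,\dots,v_n)\leq\tfrac13(d_1+\dots+d_n)+C
\]
whenever $v_k\in V_{\leq d_k}$ for $1\leq k\leq n$.
\end{lemma}
\begin{proof}
The operator $(-1)^{L_0}U$ is an automorphism of each space $V_{\leq d}$. By multilinearity we may assume that $v_k=(-1)^{L_0}Uu_k$ with $u_k\in V_{d_k}$, and that $P(t)=P(v_1,\dots,v_n)$ is nonzero. Put $d=d_1+\dots+d_n$.

Let $\varphi:\W\to\D$ be the inclusion. Applying $F_\varphi$ to the coefficients of the irregular vectors, we define
\[
F^\beta(u;z,\tau,t)=F_\varphi(u,\psi^\beta(t);z,\tau),\qquad\Delta(z,\tau,t)=\det\bigl(F^\beta(u_k;z,\tau,t)\bigr)_{\beta,k}.
\]
These are formal series in $t$ and $\log t$. Each coefficient of $\Delta$ is a finite sum of products of two-point functions, so it is elliptic in $z$ and holomorphic off the lattice.

We first determine how $\Delta$ transforms. Let $Z_\varphi|\gamma=Z_{\varphi'}$ with $\varphi'\in\Hom_V(\W,\D)$. Each $\varphi'(\psi^\beta)$ again satisfies \eqref{irr}. Hence $\varphi'(\psi^\beta)=\sum_{\beta'}S_{\beta\beta'}\psi^{\beta'}$ for a constant matrix $S$. Moreover $j^{-L_0}\psi^\beta(t)=\psi^\beta(t/j)$. Thus \eqref{cov} gives
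\[
j^{-|u|}F^\beta(u;z/j,\gamma\tau,t/j)=\sum_{\beta'}S_{\beta\beta'}F^{\beta'}(u;z,\tau,t),
\]
and therefore
\begin{align}\label{dcov}
\Delta(z/j,\gamma\tau,t/j)=(\det S)\,j^{d}\,\Delta(z,\tau,t).
\end{align}

Next we expand $\Delta$. By \eqref{irr} we have $U\psi^\beta=e^{c_2p(\w)t^2}\psi^\beta$. For $b_\alpha\in H^i$, let $Q_\alpha(u)$ be the $b_\alpha$-coordinate of $\sum_{k,l}\xi^i_{k,l}(u)(q/y)^ky^l$. It is a power series in $y$ and $q/y$ over $\C[t]$. If $\psi^\beta$ has coefficients in $\D^i$, then \eqref{exp} says that
\[
F^\beta(u;z,\tau,t)=e^{c_2p(\w)t^2}q^{\varepsilon_i}\sum_\alpha\psi^\beta(b_\alpha)Q_\alpha(u).
\]
Take determinants and use Lemma \ref{H}\,(2). We obtain
\begin{align}\label{dexp}
\Delta=t^\sigma e^{g(t)}q^\varepsilon Q(t),\qquad Q(t)=\det\bigl(Q_\alpha(u_k)\bigr).
\end{align}
Here $g=g_0+nc_2p(\w)t^2\in t\,\C[t]$ and $\varepsilon=\sum_i\varepsilon_i\,{\rm rank}\,H^i$ do not depend on the $u_k$. By Lemma \ref{H}\,(1), the coefficient of $(q/y)^ky^l$ in $Q(t)$ has degree at most $k+l+nC_0$. In the same way, \eqref{top} gives
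\begin{align}\label{dtop}
\Delta(\pi i,\tau,t)=t^\sigma e^{g(t)}q^\varepsilon\bigl(P(t)+O(q)\bigr),
\end{align}
coefficientwise in $t$.

Now we remove the exponential factor. Fix a positive integer $N>\deg g$, so that $\sum_{\zeta^N=1}g(\zeta t)=0$. By \eqref{dexp}, $\widetilde\Delta=t^{-\sigma}\Delta$ is a power series in $t$. Define functions $\Pi_D(z,\tau)$ by
\[
\sum_{D\geq0}\Pi_D(z,\tau)t^D=\prod_{\zeta^N=1}\widetilde\Delta(z,\tau,\zeta t)=q^{N\varepsilon}\prod_{\zeta^N=1}Q(\zeta t).
\]
By \eqref{dcov}, the line spanned by $\Pi_D$ is stable in weight $D+N(\sigma+d)$. By the bound on the coefficients of $Q$, the expansion of $q^{-N\varepsilon}\Pi_D$ in $y$ and $q/y$ starts in total degree at least $D-NnC_0$. By \eqref{dtop}, $q^{-N\varepsilon}\Pi_D(\pi i,\tau)$ is bounded at the cusp, and its constant term is the coefficient of $t^D$ in $\prod_\zeta P(\zeta t)$.

Take $D=N\deg P$, so that this constant term is nonzero. Lemma \ref{half}, applied to the line spanned by $\Pi_D$, gives
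\[
N\deg P-NnC_0+3N\re\varepsilon\leq\frac N4\left(\deg P+\re\sigma+d\right).
\]
This is the desired inequality, with $C=\frac13(\re\sigma+4nC_0-12\re\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\M$ be a $C_1$-family which is modular for every module. By Theorem \ref{fg}, $R$ is finitely generated. Suppose that $R$ is infinite dimensional. Then some homogeneous element of positive degree is not nilpotent, and the Nullstellensatz provides a homomorphism $p$ as in Section \ref{s5}. Proposition \ref{lower} and Lemma \ref{upper} give $kh\leq kh/3+C'$ for all large $k$, with $C'$ independent of $k$. This is impossible, so $V$ is $C_2$-cofinite. It is rational by Theorem \ref{known}\,(2).
\end{proof}

The proof uses modularity only for the two modules $V$ and $\W$. In the setting of Moore and Seiberg, the theorem takes the following form.

\begin{corollary}
Let $V$ be a simple self-dual vertex operator algebra of CFT type. Suppose that every module is completely reducible, and that the simple modules are finite in number and $C_1$-cofinite. Then $V$ is $C_2$-cofinite if and only if the set of simple modules is modular for every simple module.
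\end{corollary}
\begin{proof}
Every module is a finite direct sum of simple modules, and modularity for $W_1$ and $W_2$ implies modularity for $W_1\oplus W_2$. This gives the ``if'' part. If $V$ is $C_2$-cofinite, every finitely generated weak module is a module in our sense (see \cite[Section 3]{WY}). Hence $V$ is rational, and Theorem \ref{known}\,(1) applies.
\end{proof}

Finally, recall that a strongly finitely generated $V$ is \emph{quasi-lisse} if the Poisson variety ${\rm Specm}\,R$ has finitely many symplectic leaves \cite{AK}. In this case Zhu's trace functions suffice.

\begin{theorem}\label{ql}
Let $V$ be a simple self-dual quasi-lisse vertex operator algebra of CFT type. If $V$ has a $C_1$-family which is modular for $V$, then $V$ is $C_2$-cofinite and rational.
\end{theorem}
\begin{proof}
Suppose that $R$ is infinite dimensional. Take $p$ and $\theta(t)$ as in Section \ref{s5}, and put $\psi=\iota(\theta(t))$. The formal power series solutions of \eqref{ode} are entire, so $\psi(\xi)$ is an entire function for each $\xi\in E$.

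The $\C^\times$-action defined by the grading permutes the finitely many leaves, and so preserves each of them. Its generating vector field is therefore Hamiltonian at $p$. That is, there are finitely many $a^h\in V_h$, $h\geq1$, with
\[
|v|\,p(v)=\sum_hp(a^h_{(0)}v)\quad\text{for all homogeneous }v\in V.
\]
Since $\w$ is Poisson central in $R$, we get $p(\w)=0$, so every $\theta_D$ is primary. We also get $t\partial_t\theta(t)=\sum_h(-t)^{1-h}(a^h_{(0)})^\dagger\theta(t)$. By \eqref{adj}, \eqref{res} and \eqref{shift}, this means that
\[
t\partial_t\psi(\xi)=\sum_ht^{1-h}\psi(B_h\xi),
\]
where $B_h$ is an operator on $E$ raising levels by at most $h-1$.

Let $\mathcal O$ be the $\C[t^{-1}]$-span of the functions $t^{-\ell}\psi(\xi)$ with $\ell\geq0$ and $\xi\in E_{\leq\ell}$. The last identity shows that it is stable under $t\partial_t$. By Lemma \ref{red} and \eqref{rel}, it is finitely generated. Its generators thus satisfy a system $t\partial_tv=A'(t^{-1})v$ with $A'$ polynomial. Hence there is an integer $C\geq0$ such that every element of $\mathcal O$ is $O(|t|^C)$ as $t\to\infty$.

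It follows that $\psi(\xi)$ is a polynomial of degree at most $\ell+C$ for $\xi\in E_{\leq\ell}$. So $\iota(\theta_D)$ vanishes on $E_{\leq D-C-1}$. But $\theta_D\neq0$ for infinitely many $D$, which contradicts Proposition \ref{prim}. Therefore $V$ is $C_2$-cofinite, and it is rational by Theorem \ref{known}\,(2).
\end{proof}

\end{document}
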